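\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\scal}[1]{\langle #1 \rangle}

\begin{document}

\title{\sc Strichartz inequalities for the wave equation\\ on contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the optimal Strichartz inequalities for the sub-Riemannian wave equation on an arbitrary closed contact manifold. We first show that, although the injectivity radius is zero at every point, the inequalities obtained by Bahouri, G\'erard and Xu on the Heisenberg group remain true locally in time, with no loss of derivatives. We then show that they cannot be improved, on any such manifold and for any pair of exponents. As an application, in dimension $2n+1$ the defocusing wave equation is globally well posed in the energy space for powers up to $\frac{4n+3}{4n-1}$. For all larger powers, including the energy critical one, the first Picard iterate is unbounded.
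\end{abstract}

\section{Introduction}

Strichartz inequalities quantify what a dispersive wave gains over the Sobolev embedding when its Lebesgue norms are averaged in time. For the wave equation on $\R^d$, $d\ge2$, they read
\begin{equation}\label{stri}
\|\Psi\|_{L^p([0,1];L^q)}\le C\big(\|\Psi(0)\|_{H^\sigma}+\|\partial_t\Psi(0)\|_{H^{\sigma-1}}\big),
\end{equation}
with $\sigma=d(\frac12-\frac1q)-\frac1p$, provided that $p>2$, $2\le q<\infty$ and $\frac2p+\frac{d-1}q\le\frac{d-1}2$ (see \cite{KT}). They carry over to closed Riemannian manifolds \cite{Kap}, thanks to a parametrix which is valid up to the injectivity radius.

A positive injectivity radius is not always needed. Bouclet \cite{Bou} proved that (\ref{stri}) holds in the cusps of a surface once the zero angular modes are removed. His idea is to cut the cusp into shells of fixed width and to use only a Sobolev inequality in the collapsing direction. All the dispersion is then drawn from the one remaining direction, mode by mode, through the Van der Corput lemma, and the width of the shell drops out of the final estimate.

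We apply this idea to sub-Riemannian geometry, where the injectivity radius vanishes everywhere. The basic result in that field is due to Bahouri, G\'erard and Xu \cite{BGX}. They showed that waves on the Heisenberg group decay like $|t|^{-1/2}$, whatever the dimension, and deduced Strichartz inequalities for $\frac2p+\frac1q\le\frac12$. This was extended to groups of Heisenberg type in \cite{DH}, and inequalities in anisotropic norms were found in \cite{BBG}. More recent works treat Baouendi--Grushin operators \cite{BL} and restriction estimates on the Heisenberg nilmanifold \cite{BF}. All of these rely on an exact separation of variables.

For variable coefficients much less is known. The propagation of singularities was described by Melrose \cite{Mel}, and the usual Fourier integral parametrix is available where the operator is elliptic \cite{MMN}. That parametrix degenerates near the characteristic set, which is where the worst waves live. To our knowledge it has remained open whether the inequalities of \cite{BGX} survive a change of metric, even in dimension three. We settle this question for all contact structures.

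\medskip

Let $M$ be a closed manifold of dimension $2n+1$, $n\ge1$, with a contact distribution $\mathcal D\subset TM$. We fix any smooth metric on $\mathcal D$ and any smooth positive density on $M$. They define a horizontal gradient $\nabla_{\mathcal D}$ and the sub-Laplacian
$$\Lc=\nabla_{\mathcal D}^*\nabla_{\mathcal D}\ge0,$$
which is selfadjoint, with discrete spectrum and smooth eigenfunctions. From now on $\|f\|_{H^\sigma}=\|(1+\Lc)^{\sigma/2}f\|_{L^2}$. The homogeneous dimension of $M$ is $Q=2n+2$, and we set
\begin{equation}\label{sigma}
\rho=\frac12-\frac1q,\qquad \sigma(p,q)=Q\rho-\min\Big(\frac1p,\frac\rho2\Big).
\end{equation}
The Sobolev embedding corresponds to the exponent $Q\rho$.

\begin{theo}[Wave-Strichartz estimates on contact manifolds]\label{th1}
Let $1\le p\le\infty$ and $2\le q<\infty$. Then (\ref{stri}) holds with $\sigma=\sigma(p,q)$ for all solutions to $\partial_t^2\Psi+\Lc\Psi=0$ on $M$. If $q=\infty$, it holds for all $\sigma>\sigma(p,\infty)$.
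\end{theo}

When $\frac2p+\frac1q\le\frac12$, we have $\sigma(p,q)=Q\rho-\frac1p$. This is the scale invariant exponent of \cite{BGX}, so nothing is lost. The next theorem shows that no geometry does better.

\begin{theo}[Optimality on every contact manifold]\label{th2}
Let $1\le p\le\infty$, $2<q\le\infty$ and $\sigma<\sigma(p,q)$. Then (\ref{stri}) fails for smooth solutions to $\partial_t^2\Psi+\Lc\Psi=0$, whatever $M$, $\mathcal D$, the metric and the density are.
\end{theo}

We turn to the defocusing equation
\begin{equation}\label{nlw}
\partial_t^2\Psi+\Lc\Psi+|\Psi|^{\kappa-1}\Psi=0 ,
\end{equation}
with complex valued $\Psi$, and set $\kappa_*=\frac{4n+3}{4n-1}$.

\begin{coro}[Global well posedness in the energy space]\label{cor}
Let $1<\kappa\le\kappa_*$ and $p=\frac{4\kappa}{\kappa-1}$. For all data in $H^1\times L^2$, (\ref{nlw}) has a unique solution in $C(\R;H^1)\cap C^1(\R;L^2)\cap L^p_{\rm loc}(\R;L^{2\kappa})$. On bounded time intervals, the flow is Lipschitz on bounded sets of data.
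\end{coro}

\begin{theo}[The iteration fails above $\kappa_*$]\label{th3}
Let $\kappa>\kappa_*$. For $f\in C^\infty(M)$, set $u=e^{it\sqrt\Lc}f$ and let $w$ solve $\partial_t^2w+\Lc w=|u|^{\kappa-1}u$ with zero Cauchy data. Then
$$\sup_{\|f\|_{H^1}\le1}\big(\|w(1)\|_{H^1}+\|\partial_tw(1)\|_{L^2}\big)=+\infty .$$
\end{theo}

In dimension three, the Sobolev embedding alone covers $\kappa\le2$, Corollary \ref{cor} reaches $\kappa=7/3$, and the energy critical power is $\kappa=3$. So, unlike in $\R^3$, the threshold of the iteration method lies strictly below the scaling one. Theorem \ref{th3} concerns only that method. We do not decide whether smooth solutions are global for $\kappa>\kappa_*$.

\medskip

The proof of Theorem \ref{th1} is guided by the following picture. Let $N$ be the frequency along $\mathcal D$ and $\mu$ the frequency across $\mathcal D$. The relevant range is $N\le\mu\le N^2$, and we set
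\begin{equation}\label{param}
\theta=N/\mu\in[N^{-1},1],\qquad k=N^2/\mu=\theta N\in[1,N].
\end{equation}
On the Heisenberg group, a geodesic with these frequencies is a helix of radius $\approx\theta$. It has a conjugate point after a time $\approx\theta$ and it moves along its axis at speed $\approx\theta$. On three dimensional contact manifolds, a similar spiraling is studied in \cite{CHT}.

Thus $\theta$ plays the role of the width of a cusp. The dyadic ranges of $\mu$, which are also used in \cite{MS}, replace the shells of \cite{Bou}, and the Landau levels replace the angular modes. As in \cite{Bou}, we use dispersion in only one direction, here the axis of the helix.

The difficulty is that on $M$ the variables do not separate. However a wave stays for a unit time in a box of size $\theta$. Freezing the metric in that box changes $\sqrt\Lc$ by $O(\theta N)=O(k)$, which is harmless for a time $1/k$. Adding up $k$ time intervals costs a factor $k^{1/4}$ in $L^4_tL^\infty$. This is more than repaid by the Sobolev inequality, whose constant on a shell is $N^n\mu^{1/2}=N^{Q/2}k^{-1/2}$.

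Working on frequency dependent time intervals goes back to \cite{BC,Tat,BGT}. Paying for them by the gain from a thin frequency localization is an idea of Smith and Sogge for manifolds with boundary \cite{SS,BSS}. The main new step is the localization near the axis of a helix by operators which commute exactly with the horizontal vector fields. It is a form of the guiding center of a charged particle.

Section \ref{s2} deals with constant coefficients, and Section \ref{s3} with the localization operators. We prove Theorem \ref{th1} and Corollary \ref{cor} in Section \ref{s4}, and Theorems \ref{th2} and \ref{th3} in Section \ref{s5}.

\section{Separation of variables and dispersion estimates}\label{s2}

\subsection{Separation of variables}

The Heisenberg group $\He$ is $\R^{2n}\times\R$, with points $P=(x,z)$ and product
$$(x,z)(x',z')=\big(x+x',z+z'+\tfrac12Jx\cdot x'\big),\qquad J=\begin{pmatrix}0&-I\\ I&0\end{pmatrix}.$$
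The Lebesgue measure is invariant under left and right translations. The horizontal left invariant vector fields are
$$X_j=\partial_{x_j}+\tfrac12(Jx)_j\,\partial_z,\qquad 1\le j\le2n.$$
We write $X^\alpha$ for an ordered product of $|\alpha|$ of them, and $D_z=-i\partial_z$. In this section
$$\Lc_0=-\sum_{i,j}g^{ij}X_iX_j ,$$
where $g$ is a constant symmetric matrix with spectrum in $[\Lambda^{-1},\Lambda]$. All bounds are uniform in such $g$.

If $S$ is a symplectic matrix, $(x,z)\mapsto(Sx,z)$ is an automorphism of $\He$ preserving the measure and $\partial_z$. By Williamson's normal form we may thus assume that
\begin{equation}\label{will}
\Lc_0=-\sum_{j=1}^nb_j(X_j^2+X_{n+j}^2),\qquad b_j\in[\Lambda^{-1},\Lambda].
\end{equation}
After a Fourier transform in $z$, with dual variable $\tau$, this is a sum of $n$ planar Landau Hamiltonians. Its eigenvalues are $E_\nu|\tau|$, where $\nu\in\mathbb N^n$ and $E_\nu=\sum_jb_j(2\nu_j+1)$. The formula for the Landau projections (see \cite{Tha}) shows that $\Phi(\Lc_0,D_z)$ is the group convolution with
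\begin{equation}\label{kernel}
(2\pi)^{-n-1}\sum_{\nu}\int e^{i\tau z}\,\Phi(E_\nu|\tau|,\tau)\prod_{j=1}^n\ell_{\nu_j}\big(|\tau|r_j^2/2\big)\,|\tau|^n\,d\tau .
\end{equation}
Here $r_j^2=x_j^2+x_{n+j}^2$, and $\ell_l(s)=e^{-s/2}L_l(s)$ is the $l$-th Laguerre function. We only need that
\begin{equation}\label{lag}
\sup_{s\ge0}|\ell_l(s)|\le1,\qquad\int_0^\infty s\,\ell_l'(s)^2\,ds\le l+\tfrac12 .
\end{equation}
The first bound is classical. For the second, multiply the equation $(s\ell_l')'+(l+\frac12-\frac s4)\ell_l=0$ by $\ell_l$, integrate, and use $\int_0^\infty\ell_l^2=1$.

\subsection{Dispersion estimates}

We fix a real $\chi\in C_0^\infty(\frac12,2)$ such that $\sum_{\lambda\in2^{\mathbb Z}}\chi(s/\lambda)=1$ for $s>0$. The next proposition is a variant of the estimate of \cite{BGX} which keeps track of the vertical frequency.

\begin{prop}[Estimate on one shell]\label{shell}
For $N,\mu>0$, let $U(t)=e^{it\sqrt{\Lc_0}}\chi(\sqrt{\Lc_0}/N)\chi(|D_z|/\mu)$. Then $U(t)=0$ unless $\mu\lesssim N^2$, and
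$$\|U(t)f\|_{L^4(\R;L^\infty)}\lesssim N^n\mu^{3/8}\|f\|_{L^2}.$$
\end{prop}

\begin{proof}
Let $k=N^2/\mu$ and apply (\ref{kernel}) to $U(t)U(0)^*$. Only the $\nu$ with $E_\nu\approx k$ contribute. Hence $k\gtrsim1$ and there are $O(k^n)$ of them. Setting $\tau=\pm\mu\eta$, each term is a constant times
$$\mu^{n+1}\int_{1/2}^2e^{i(\pm\mu z\eta+t\sqrt{E_\nu\mu}\sqrt\eta)}A(\eta)\,d\eta,$$
where
$$A(\eta)=\chi\big(\sqrt{E_\nu\mu\eta}/N\big)^2\chi(\eta)^2\eta^n\prod_j\ell_{\nu_j}(\mu\eta r_j^2/2).$$
For any $c\ge0$, (\ref{lag}) gives $\int_{1/2}^2|\partial_\eta[\ell_l(c\eta)]|^2d\eta\le2l+1$. So $\|A\|_{L^2}\lesssim1$ and $\|A'\|_{L^2}\lesssim k^{1/2}$, uniformly in $x$. It follows that
$$\|\widehat A\|_{L^1}\lesssim\|A\|_{L^2}^{1/2}\|A'\|_{L^2}^{1/2}\lesssim k^{1/4}.$$
We write $A$ as the inverse Fourier transform of $\widehat A$, which only adds a linear term to the phase. The second derivative of the phase has size $|t|\sqrt{E_\nu\mu}\approx N|t|$. The Van der Corput lemma \cite[Ch.~VIII]{Ste} then gives
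$$\|U(t)U(s)^*\|_{L^1\to L^\infty}\lesssim k^n\mu^{n+1}k^{1/4}(N|t-s|)^{-1/2}=N^{2n}\mu^{3/4}|t-s|^{-1/2}.$$
Convolution with $|t|^{-1/2}$ maps $L^{4/3}(\R)$ to $L^4(\R)$, so the $TT^*$ argument yields the result.
\end{proof}

Our functions will not be exactly localized in frequency. We thus introduce
$$\|f\|_{N,\mu}=\sum_{|\alpha|\le2n}\ \sum_{e=0}^1N^{-|\alpha|}\mu^{-e}\|X^\alpha\partial_z^ef\|_{L^2}.$$

\begin{prop}[Strichartz estimate with frozen coefficients]\label{frozen}
Let $N,\mu>0$, let $I$ be a compact interval and $t_0\in I$. If $w\in C_0^\infty(\R\times\He)$, then
$$\|w\|_{L^4(I;L^\infty)}\lesssim N^{n+\frac18}\mu^{\frac5{16}}\Big(\|w(t_0)\|_{N,\mu}+\frac1N\|\partial_tw(t_0)\|_{N,\mu}+\frac1N\int_I\|(\partial_t^2+\Lc_0)w\|_{N,\mu}\,dt\Big).$$
\end{prop}

\begin{proof}
Decompose $f$ into dyadic pieces with $\sqrt{\Lc_0}\approx N'$ and $|D_z|\approx\mu'$. The $L^2$ norm of such a piece is
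$$\lesssim(1+N'/N)^{-2n}(1+\mu'/\mu)^{-1}\|f\|_{N,\mu}.$$
Since $\mu'\lesssim N'^2$, the constant in Proposition \ref{shell} is $\lesssim N'^{\,n+1/8}\mu'^{\,5/16}$. For the operator $\sin(t\sqrt{\Lc_0})/\sqrt{\Lc_0}$, it is $\lesssim N'^{\,n-7/8}\mu'^{\,5/16}$.

Both exponents of $N'$ lie in $(0,2n)$, and that of $\mu'$ lies in $(0,1)$. The sums over $N'$ and $\mu'$ are therefore dominated by $N'\approx N$, $\mu'\approx\mu$. This treats the homogeneous equation. The source term is handled by Duhamel's formula and Minkowski's inequality.
\end{proof}

\section{Spatial localization}\label{s3}

Let $1\le N\le\mu\le N^2$, and let $\theta,k$ be as in (\ref{param}). For $(y,s)\in\R^{2n}\times\R$, set $h=h(y,s)=(y/N,s/\mu)\in\He$. To $a\in C_0^\infty(\R^{2n+1})$ we associate the two averages
$$A_af(P)=\int a(y,s)f(hP)\,dy\,ds,\qquad R_af(P)=\int a(y,s)f(Ph)\,dy\,ds .$$
We write $R_a^{N,\mu}$ when the parameters matter.

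The operator $R_a$ commutes with left translations. It will serve as a frequency cutoff. The operator $A_a$ satisfies
\begin{equation}\label{comm}
X_jA_a=A_aX_j,\qquad\mu^{-1}\partial_zA_a=-A_{\partial_sa},
\end{equation}
so it commutes with $\Lc_0$ for every constant $g$. The next lemma shows that it nevertheless acts as a cutoff to the tube $|x|\lesssim\theta$, on functions with horizontal frequency $O(N)$.

We fix $m=3n+3$. A family of functions $b$ is called \emph{admissible} if $b=\partial_s^m\tilde b$, where the functions $\tilde b$ are supported in a fixed ball $B\subset\R^{2n+1}$ and have uniformly bounded derivatives of each order. If the family $b$ is admissible, so is $\partial_sb$.

\begin{lemm}[Localization near the axis]\label{axis}
Uniformly in $N,\mu$ and in $b$ in an admissible family,
$$|A_bf(P)|\lesssim\scal{x/\theta}^{-m}\sum_{|\alpha|\le m}N^{-|\alpha|}\int_B|(X^\alpha f)(hP)|\,dy\,ds,\qquad P=(x,z).$$
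\end{lemm}

\begin{proof}
Since $hP=(x+\frac yN,\ z+\frac s\mu+\frac1{2N}Jy\cdot x)$, we have
$$(X_jf)(hP)-N\partial_{y_j}[f(hP)]=\Big((Jx)_j+\frac{(Jy)_j}{2N}\Big)\mu\,\partial_s[f(hP)].$$
Multiplying by $a/N$ and integrating by parts gives
\begin{equation}\label{key}
-\frac{(Jx)_j}\theta A_{\partial_sa}f=A_a(N^{-1}X_jf)+A_{\partial_{y_j}a}f+\frac1{2k}A_{(Jy)_j\partial_sa}f .
\end{equation}
Recall that $k\ge1$. If $\partial_sa$ is an $l$-th derivative in $s$ of a test function, the three kernels on the right are $(l-1)$-th derivatives in $s$ of test functions. We can thus apply (\ref{key}) up to $m$ times.

It follows that, for $|\gamma|\le m$, $(x/\theta)^\gamma A_bf$ is a finite combination, with bounded coefficients, of terms $A_{b'}(N^{-|\alpha|}X^\alpha f)$. Here $|\alpha|\le m$, and $b'$ is bounded and supported in $B$. Taking absolute values proves the lemma.
\end{proof}

On a box of size $\theta$, the two averages are essentially the same. We set $f_{P_0}(P)=f(P_0P)$, and
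$$\beta(P)=\beta_0(z/\theta),\qquad\beta_0\in C_0^\infty(-2,2),\quad\beta_0=1\ \text{on}\ [-1,1].$$

\begin{lemm}[Reconstruction]\label{recon}
Let $a\in\partial_s^mC_0^\infty(\R^{2n+1})$ and let $K\subset\He$ be compact. For $\xi\in[-1,1]^{2n}$ and $|\gamma|\le n+1$, set
$$b_{\gamma,\xi}(y,s)=\partial_\xi^\gamma\big[a(y,s-J\xi\cdot y)\big].$$
This family is admissible. There is a compact set $K'$, independent of $N$ and $\mu$, such that for all $f\in C_0^\infty(\He)$ supported in $K$,
$$\|R_af\|_{L^\infty}^2\lesssim\theta^{-2n-1}\sum_{|\gamma|\le n+1}\int_{[-1,1]^{2n}}\int_{K'}\|\beta A_{b_{\gamma,\xi}}f_{P_0}\|_{L^\infty}^2\,dP_0\,d\xi .$$
\end{lemm}

\begin{proof}
Admissibility is clear. The group law gives
$$P\,h(y,s)=h\big(y,s+J(x/\theta)\cdot y\big)\,P .$$
Hence, for $P$ in the box $B_\theta=[-\theta,\theta]^{2n+1}$,
$$R_af(P_0P)=R_af_{P_0}(P)=\big(\beta A_{b_{0,\xi}}f_{P_0}\big)(P)\big|_{\xi=x/\theta}.$$
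The Sobolev inequality in the variable $\xi$ then shows that
$$\sup_{P\in B_\theta}|R_af(P_0P)|^2\lesssim\sum_{|\gamma|\le n+1}\int_{[-1,1]^{2n}}\|\beta A_{b_{\gamma,\xi}}f_{P_0}\|_{L^\infty}^2\,d\xi .$$
Given $P'$ in the support of $R_af$, the points $P_0$ such that $P'\in P_0B_\theta$ form a set of measure $(2\theta)^{2n+1}$, contained in a fixed compact set $K'$. We conclude by averaging over this set.
\end{proof}

\section{Strichartz estimates}\label{s4}

\subsection{Reduction of the problem}

We use three standard facts about $\Lc$. Below $V,V_1,V_2,\dots$ are smooth sections of $\mathcal D$. The first fact is the estimate of Rothschild and Stein \cite{RS},
\begin{equation}\label{RS}
\|V_1\cdots V_jf\|_{L^2}\lesssim\|f\|_{H^j}.
\end{equation}
The second concerns the heat kernel. For $0<t\le1$, its horizontal derivatives of order $j\ge0$ are $O(t^{-(Q+j)/2}e^{-d^2/Ct})$, where $d$ is the sub-Riemannian distance \cite{JSC}. Small balls of radius $r$ have volume $\approx r^Q$ \cite{NSW}. Hence, for $\lambda\ge1$,
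\begin{equation}\label{heat}
\|e^{-\Lc/\lambda^2}\|_{L^2\to L^\infty}\lesssim\lambda^{Q/2},\qquad\|Ve^{-\Lc/\lambda^2}\|_{L^\infty\to L^\infty}\lesssim\lambda .
\end{equation}
Thirdly, these Gaussian bounds imply that Mikhlin multipliers of $\Lc$ are bounded on $L^q$ for $1<q<\infty$ \cite{DOS}. With Khintchine's inequality, this gives the Littlewood-Paley estimate
\begin{equation}\label{LP}
\|f\|_{L^q}\lesssim\|f\|_{L^2}+\Big(\sum_{\lambda=1,2,4,\dots}\|\chi(\sqrt\Lc/\lambda)f\|_{L^q}^2\Big)^{1/2},\qquad2\le q<\infty .
\end{equation}

Let $\mathcal E_\lambda$ be the span of the eigenfunctions of $\sqrt\Lc$ with eigenvalue at most $\lambda$. Theorem \ref{th1} reduces to the following endpoint estimate.

\begin{prop}[Frequency localized endpoint estimate]\label{endp}
For $\lambda\ge1$ and $f\in\mathcal E_\lambda$,
$$\|e^{it\sqrt\Lc}f\|_{L^4([0,1];L^\infty)}\lesssim\lambda^{\frac Q2-\frac14}\|f\|_{L^2}.$$
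\end{prop}

This in turn is a consequence of an estimate on $\He$, for one shell and a short time.

\begin{prop}[Microlocal Strichartz estimate]\label{micro}
Let $g=(g^{ij})$ be a smooth field of positive definite symmetric matrices on $\He$, constant outside a compact set. Let $K\subset\He$ be compact and $a\in\partial_s^mC_0^\infty(\R^{2n+1})$. For $v\in C^\infty(\R\times\He)$ supported in $\R\times K$, set
$$F=\partial_t^2v-\sum_{i,j}g^{ij}X_iX_jv,\qquad\mathcal V=\sum_{|\alpha|\le5n+5}N^{-|\alpha|}\Big(|X^\alpha v|+\frac{|X^\alpha\partial_tv|}N+\frac{|X^\alpha F|}N\Big).$$
Then, for $1\le N\le\mu\le N^2$ and every compact interval $I$ of length $1/k$,
$$\|R^{N,\mu}_av\|_{L^4(I;L^\infty)}\le CN^{n+\frac34}k^{-\frac5{16}}\sup_{t\in I}\|\mathcal V(t)\|_{L^2},$$
where $C$ depends only on $g$, $K$ and $a$.
\end{prop}

Its proof is given in Subsection \ref{pfmicro}. We first derive the other statements from it.

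\begin{proof}[Proof of Proposition \ref{endp}]
Let $C_\lambda$ be the norm of the map $f\mapsto u=e^{it\sqrt\Lc}f$ from $\mathcal E_\lambda$ to $L^4([0,1];L^\infty)$. It is finite, since $\mathcal E_\lambda$ is a finite dimensional space of smooth functions. Let $\|f\|_{L^2}=1$, and let $N\ge\lambda$ be a power of $2$, to be chosen. The implicit constants below depend neither on $\lambda$ nor on $N$.

By Darboux's theorem, $M$ is covered by finitely many charts with values in $\He$ in which $\mathcal D$ is spanned by the $X_j$. In such a chart,
\begin{equation}\label{chart}
\Lc=-\sum_{i,j}g^{ij}X_iX_j+\sum_jc_jX_j,
\end{equation}
with smooth coefficients and $g$ symmetric positive definite. Let $\zeta$ be an element of a subordinate partition of unity and let $v=\zeta u$. We extend $g$ from a neighborhood of the support of $\zeta$ as in Proposition \ref{micro}. Then
$$F=[\Lc,\zeta]u-\sum_jc_jX_j(\zeta u)$$
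involves at most one horizontal derivative of $u$. So (\ref{RS}) gives $\sup_t\|\mathcal V(t)\|_{L^2}\lesssim1$.

Choose test functions $a_1(y)$ and $a_2(s)$ with integral $1$, such that $\int s^la_2(s)\,ds=0$ for $1\le l<m$. Set
$$a_0=a_1(y)a_2(s),\qquad a=a_1(y)\big(2a_2(2s)-a_2(s)\big).$$
Then $a\in\partial_s^mC_0^\infty$ and $R_a^{N,\mu}=R_{a_0}^{N,2\mu}-R_{a_0}^{N,\mu}$. Summing over the powers of two $\mu\in[N,N^2)$, we obtain
\begin{equation}\label{tele}
v=\big(v-R_{a_0}^{N,N^2}v\big)+R_{a_0}^{N,N}v+\sum_\mu R_a^{N,\mu}v .
\end{equation}
We estimate the three terms in $L^4([0,1];L^\infty)$.

For the last one, we cut $[0,1]$ into $k$ intervals and apply Proposition \ref{micro} on each. Since $k$ runs over powers of two, this term is
$$\lesssim\sum_kk^{\frac14}N^{n+\frac34}k^{-\frac5{16}}\lesssim N^{n+\frac34}.$$
The middle term is $O(N^{n+1/2})$ by the Cauchy--Schwarz inequality.

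For the first term, note that $(y/N,s/N^2)$ is joined to the origin by a horizontal curve of length $O(1/N)$ when $(y,s)$ is bounded. Therefore
$$\|v-R_{a_0}^{N,N^2}v\|_{L^\infty}\lesssim N^{-1}\max_j\|X_jv\|_{L^\infty}.$$
We can write $u=e^{-\Lc/\lambda^2}e^{it\sqrt\Lc}f'$, with $f'\in\mathcal E_\lambda$ and $\|f'\|_{L^2}\le e$. By (\ref{heat}), it follows that $\|X_jv\|_{L^4([0,1];L^\infty)}\lesssim\lambda C_\lambda$.

Adding the contributions of all charts, we find a constant $C_0\ge1$ such that
$$C_\lambda\le C_0\frac\lambda NC_\lambda+C_0N^{n+\frac34}.$$
We take $N\in[2C_0\lambda,4C_0\lambda)$ and absorb the first term. Since $n+\frac34=\frac Q2-\frac14$, this is the claimed bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By H\"older's inequality in time, we may assume that $\frac1p\le\frac\rho2$, so that $p\ge4$. The case $q=2$ is the energy estimate, so let $q>2$.

Let $f\in\mathcal E_\lambda$ with $\|f\|_{L^2}=1$, and $u=e^{\pm it\sqrt\Lc}f$. The two signs are exchanged by complex conjugation. By (\ref{heat}), $|u|\lesssim\lambda^{Q/2}$. Together with Proposition \ref{endp}, this gives
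$$\|u\|_{L^r([0,1];L^\infty)}\lesssim\lambda^{\frac Q2-\frac1r},\qquad r\ge4 .$$
We use this with $r=2\rho p$. Since $\|u(t)\|_{L^q}\le\|u(t)\|_{L^\infty}^{2\rho}$, we get
$$\|u\|_{L^p([0,1];L^q)}\lesssim\lambda^{Q\rho-\frac1p}.$$
This applies to each $\chi(\sqrt\Lc/\lambda)\Psi$, which is a sum of two half waves. If $q<\infty$, we sum over $\lambda$ by (\ref{LP}) and Minkowski's inequality. If $q=\infty$, we use the triangle inequality, at the cost of an arbitrarily small power of $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $q=2\kappa$ and $p=\frac{4\kappa}{\kappa-1}$, we have
$$\sigma(p,q)=\frac{(4n+3)(\kappa-1)}{4\kappa}\le1 .$$
Theorem \ref{th1} and Duhamel's formula thus control the norm of a solution in $C_tH^1\cap C^1_tL^2\cap L^p_tL^{2\kappa}$ by that of its data in $H^1\times L^2$ and that of its source in $L^1_tL^2$. On $[0,T]$, H\"older's inequality gives
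$$\big\||u|^{\kappa-1}u-|\tilde u|^{\kappa-1}\tilde u\big\|_{L^1L^2}\lesssim T^{1-\frac\kappa p}\big(\|u\|_{L^pL^{2\kappa}}+\|\tilde u\|_{L^pL^{2\kappa}}\big)^{\kappa-1}\|u-\tilde u\|_{L^pL^{2\kappa}} .$$
Here $\kappa<p$, because $\kappa<5$. The contraction principle gives existence, uniqueness and Lipschitz dependence for a time depending only on the norm of the data.

The nonlinear term is in $L^1L^2$ and $\partial_t\Psi\in L^\infty L^2$. This justifies the conservation of
$$\tfrac12\|\partial_t\Psi\|_{L^2}^2+\tfrac12\|\sqrt\Lc\Psi\|_{L^2}^2+\tfrac1{\kappa+1}\|\Psi\|_{L^{\kappa+1}}^{\kappa+1},$$
which is finite since $\kappa+1\le\frac{2Q}{Q-2}$. The norm of $(\Psi,\partial_t\Psi)$ in $H^1\times L^2$ therefore grows at most linearly, and the local result can be iterated.
\end{proof}

\subsection{Proof of Proposition \ref{micro}}\label{pfmicro}

We may assume that $\sup_I\|\mathcal V(t)\|_{L^2}=1$. We let $K'$ and $b=b_{\gamma,\xi}$ be as in Lemma \ref{recon}, and $B$ be the ball attached to this admissible family. For $P_0\in K'$, set
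$$\Lc_0=-\sum_{i,j}g^{ij}(P_0)X_iX_j,\qquad w=\beta A_bv_{P_0}.$$
All bounds below are uniform in $P_0$ and $b$.

\medskip

\noindent{\bf First step: the equation for $w$.} By left invariance of the $X_j$,
$$(\partial_t^2+\Lc_0)v_{P_0}=G:=F_{P_0}+\sum_{i,j}\big(g^{ij}_{P_0}-g^{ij}(P_0)\big)X_iX_jv_{P_0}.$$
Since $A_b$ commutes with the $X_j$,
\begin{equation}\label{eqw}
(\partial_t^2+\Lc_0)w=E:=\beta A_bG-2\sum_{i,j}g^{ij}(P_0)(X_i\beta)A_bX_jv_{P_0}+(\Lc_0\beta)A_bv_{P_0}.
\end{equation}

\noindent{\bf Second step: pointwise bounds.} Define
$$\mathcal M(t,P_0,P)=\scal{x/\theta}^{-n-1}\,\mathbf 1_{|z|\le2\theta}\int_B\mathcal V(t,P_0hP)\,dy\,ds .$$
We claim that, for each operator $D=N^{-|\alpha|}\mu^{-e}X^\alpha\partial_z^e$ with $|\alpha|\le2n$ and $e\le1$,
\begin{equation}\label{point}
|Dw|+N^{-1}|D\partial_tw|+(Nk)^{-1}|DE|\lesssim\mathcal M .
\end{equation}

We start with the cutoff. We have $X_j\beta=\frac12\theta^{-1}(Jx)_j\beta_0'(z/\theta)$. A further horizontal derivative produces either a factor $\theta^{-1}\le N$ or a component of $x/\theta$. The operator $\mu^{-1}\partial_z$ produces a factor $(\mu\theta)^{-1}=N^{-1}$. Hence
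\begin{equation}\label{beta}
|\mu^{-e}\partial_z^e\beta|\lesssim1,\qquad|\mu^{-e}\partial_z^eX^\alpha\beta|\lesssim N^{|\alpha|-1}\scal{x/\theta}^{|\alpha|}\quad\text{if }|\alpha|\ge1 ,
\end{equation}
and all these functions vanish for $|z|>2\theta$.

Next, let $|z|\le2\theta$ and $(y,s)\in B$. Since $\mu^{-1}\le N^{-1}\le\theta$, the Euclidean norm of $hP$ is $O(\theta\scal{x/\theta})$. As $g$ is Lipschitz and $P_0$ is bounded,
$$|g(P_0hP)-g(P_0)|\lesssim\theta\scal{x/\theta}.$$
A derivative $N^{-1}X_j$ falling on $g$ yields a factor $O(N^{-1})=O(\theta)$. Recalling that $\theta N^2=Nk\ge N$, we obtain
\begin{equation}\label{G}
N^{-|\alpha|}|(X^\alpha G)(t,hP)|\lesssim Nk\,\scal{x/\theta}\,\mathcal V(t,P_0hP),\qquad|\alpha|\le5n+3 .
\end{equation}

We now expand $Dw$, $D\partial_tw$ and $DE$ by the Leibniz rule. By (\ref{comm}), the fields $X_j$ pass through $A_b$, while $\mu^{-1}\partial_z$ only replaces $b$ by the admissible kernel $-\partial_sb$. We apply Lemma \ref{axis} to each term, which requires at most $2n+m=5n+3$ derivatives of $G$ and $5n+5$ derivatives of $v$.

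By (\ref{G}), the first term of (\ref{eqw}) carries a factor $Nk$. By (\ref{beta}), the other two carry a factor $N\le Nk$. The growing weights amount to at most $\scal{x/\theta}^{2n+2}$, and Lemma \ref{axis} supplies $\scal{x/\theta}^{-3n-3}$. This proves (\ref{point}).

\medskip

\noindent{\bf Third step: summation.} Let $t_0\in I$. We apply Proposition \ref{frozen} to $w$, after a cutoff in time equal to $1$ near $I$. By (\ref{point}), the Cauchy--Schwarz inequality in time and $|I|=1/k$,
\begin{equation}\label{onebox}
\|w\|_{L^4(I;L^\infty)}^2\lesssim\big(N^{n+\frac18}\mu^{\frac5{16}}\big)^2\Big(\|\mathcal M(t_0,P_0,\cdot)\|_{L^2}^2+k\int_I\|\mathcal M(t,P_0,\cdot)\|_{L^2}^2\,dt\Big).
\end{equation}
The measure is right invariant, so $\int\mathcal V(t,P_0hP)^2\,dP_0\le1$ for all $h$, $P$ and $t\in I$. Consequently
$$\int_{K'}\|\mathcal M(t,P_0,\cdot)\|_{L^2}^2\,dP_0\lesssim\int\scal{x/\theta}^{-2n-2}\,\mathbf 1_{|z|\le2\theta}\,dx\,dz\lesssim\theta^{2n+1}.$$
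Finally, we take the $L^2(I)$ norm of the inequality of Lemma \ref{recon} for $f=v(t)$, and use Minkowski's inequality and (\ref{onebox}). The powers of $\theta$ cancel, and we are left with
$$\|R_av\|_{L^4(I;L^\infty)}\lesssim N^{n+\frac18}\mu^{\frac5{16}}=N^{n+\frac34}k^{-\frac5{16}}.$$
Proposition \ref{micro} is proved. \hfill$\Box$

\section{Counterexamples}\label{s5}

\subsection{Proof of Theorem \ref{th2}}

We use wave packets in the lowest Landau level, the level which is used in \cite{BGX} to show that the decay $|t|^{-1/2}$ is optimal. For them $k\approx1$, so the coefficients can be frozen for a time independent of the frequency. Since $\sigma(p,q)>0$, we may assume that $\sigma\ge0$.

Take a Darboux chart around the origin of $\He$, in which $\Lc$ has the form (\ref{chart}). After a symplectic change of variables, the operator $\Lc_0$ associated to $g(0)$ has the form (\ref{will}). With $\omega^2=\sum_jb_j$, a direct computation gives
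$$\Lc_0e^{i\tau z-\tau|x|^2/4}=\omega^2\tau\,e^{i\tau z-\tau|x|^2/4},\qquad\tau>0 .$$
Fix a non zero $\psi\in C_0^\infty(0,1)$. For $N$ large and $\delta\in\{N^{-2},N^{-3/2}\}$, set
$$W(t,x,z)=N^n\delta^{1/2}\int e^{i\tau z-\tau|x|^2/4+i\omega t\sqrt\tau}\,\psi\big(\delta(\tau-N^2)\big)\,d\tau .$$
Then $(\partial_t^2+\Lc_0)W=0$. On the support of the integrand $\tau\approx N^2$, so Plancherel's theorem in $z$ gives $\|\partial_tW(t)\|_{L^2}\approx N$.

Let $T=\delta^2N^3\le1$ and write $\tau=N^2+\eta/\delta$. For $0\le t\le T$, the function
$$t\Big(\sqrt\tau-N-\frac\eta{2N\delta}\Big)$$
is bounded on $0\le\eta\le1$, as are all its derivatives in $\eta$. Set $z_t=-\omega t/(2N)$. Integrating by parts in $\eta$, we obtain for all $\alpha$, $e$ and $L$
\begin{equation}\label{packet}
|X^\alpha\partial_t^eW|\lesssim N^{|\alpha|+e}\,N^n\delta^{-1/2}\Big(1+N|x|+\frac{|z-z_t|}\delta\Big)^{-L},\qquad0\le t\le T .
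\end{equation}

Let $\zeta$ be supported in the chart and equal to $1$ near the origin. As $|z_t|$ and $\delta$ are $O(1/N)$,
$$|g(P)-g(0)|\lesssim N^{-1}\Big(1+N|x|+\frac{|z-z_t|}\delta\Big)$$
on the support of $\zeta$. With (\ref{packet}), this gives $\|(\partial_t^2+\Lc)(\zeta W)\|_{L^2}\lesssim N$. Let $u$ be the exact solution on $M$ with the same Cauchy data as $\zeta W$. By the energy inequality,
\begin{equation}\label{approx}
\|\partial_t(u-\zeta W)(t)\|_{L^2}\lesssim Nt,\qquad0\le t\le T .
\end{equation}

Consider the solution $\Psi=N^{-1}\partial_tu$. Its data are $N^{-1}\zeta\partial_tW(0)$ and $-N^{-1}\Lc(\zeta W(0))$. By (\ref{packet}) and interpolation, their norm in $H^\sigma\times H^{\sigma-1}$ is $O(N^\sigma)$.

On the other hand, (\ref{packet}) shows that, for a large fixed $R$, at least half of $\|\partial_tW(t)\|_{L^2}^2$ comes from the box
$$\Omega_t=\{|x|\le R/N,\ |z-z_t|\le R\delta\},$$
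on which $\zeta=1$ if $N$ is large. By (\ref{approx}), there is a fixed $\varepsilon>0$ such that $\|\Psi(t)\|_{L^2(\Omega_t)}\gtrsim1$ for $0\le t\le\varepsilon T$. The volume of $\Omega_t$ is $\approx N^{-2n}\delta$, so H\"older's inequality yields
$$\|\Psi\|_{L^p([0,1];L^q)}\gtrsim T^{1/p}\big(N^{2n}/\delta\big)^\rho .$$
For $\delta=N^{-2}$ the right hand side is $N^{Q\rho-1/p}$, and for $\delta=N^{-3/2}$ it is $N^{Q\rho-\rho/2}$. The larger of the two is $N^{\sigma(p,q)}$. Letting $N\to\infty$, we see that (\ref{stri}) forces $\sigma\ge\sigma(p,q)$. \hfill$\Box$

\subsection{Proof of Theorem \ref{th3}}

We test the first iterate against the linear solution, as in \cite{BGT2}. The function $Z=(\partial_t+i\sqrt\Lc)w$ satisfies $\partial_tZ=i\sqrt\Lc Z+|u|^{\kappa-1}u$ and $Z(0)=0$. Hence
$$(Z(1),u(1))_{L^2}=\int_0^1\|u(t)\|_{L^{\kappa+1}}^{\kappa+1}\,dt .$$
Assume that the supremum in Theorem \ref{th3} is finite. By homogeneity, $\|Z(1)\|_{L^2}\lesssim\|f\|_{H^1}^\kappa$. For $f\in\mathcal E_\lambda$, we deduce that
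$$\|e^{it\sqrt\Lc}f\|_{L^{\kappa+1}([0,1]\times M)}\lesssim\lambda^{\frac\kappa{\kappa+1}}\|f\|_{L^2}.$$
The same holds for $e^{-it\sqrt\Lc}$ by conjugation. Summing over dyadic $\lambda$, we get (\ref{stri}) for $p=q=\kappa+1$ and every $\sigma>\frac\kappa{\kappa+1}$. Theorem \ref{th2} then implies
$$\frac\kappa{\kappa+1}\ge\Big(Q-\frac12\Big)\frac{\kappa-1}{2(\kappa+1)} .$$
This means that $\kappa\le\frac{2Q-1}{2Q-5}=\kappa_*$, contrary to the assumption. \hfill$\Box$

\end{document}
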